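\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\lql}{\overline{\Q}_\ell}
\newcommand{\lqp}{\overline{\Q}_p}
\newcommand{\IG}{\mathfrak{Ig}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
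\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Fl}{\mathscr F\!\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\disc}{\mathrm{disc}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Low degree cohomology of Igusa varieties]{Low degree cohomology of Igusa varieties\\ via automorphic forms and purity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kret and Shin described $H^0$ of a non-basic Igusa variety, on a Hodge-type Shimura variety with hyperspecial level at $p$, by one-dimensional automorphic representations. Under the same hypotheses we show that these representations account for all $\ell$-adic cohomology below an explicit degree $s(b)$ determined by the Newton point. For Siegel modular varieties of genus $g\ge 3$ the range is optimal for every prime and every non-supersingular Newton polygon: if the slopes are $\lambda_1,\dots,\lambda_{2g}$, the first nonzero group after $H^0$ lies in degree exactly $\sum_i|\lambda_i-\frac12|$. The proof combines a spectral gap in the trace formula with an induction on Newton strata which excludes cancellation between degrees.
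\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An Igusa variety is the tower over a central leaf along which the universal $p$-divisible group becomes trivial. Its $\ell$-adic cohomology is the global factor in Mantovan's formula for the cohomology of a Shimura variety \cite{HK}, and it is also the cohomology of a fiber of the Hodge--Tate period map \cite{CS,DHKZ}.

The alternating sum of the cohomology groups is accessible through a stable trace formula \cite{BMS}. Less is known about the individual groups. Kret and Shin \cite{KS} determined $H^0$ from the leading term of the trace formula. That term can only come from one degree, by the Lang--Weil estimate. Smaller terms may receive contributions from several degrees, and these may cancel.

In this paper we extend their theorem from degree $0$ to a range of degrees, and we show that in the Siegel case the range cannot be enlarged. The result is a characteristic $p$ counterpart of the vanishing theorem of Borel--Wallach and Zuckerman \cite{BW}, by which only the trivial representation contributes to the cohomology of an irreducible compact locally symmetric space below the real rank.

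\subsection{The main theorem}\label{sub:main}

Let $(G,X)$ be a Shimura datum of Hodge type and $p$ a prime, possibly $2$. Let $\cG$ be a reductive model of $G$ over $\Z_p$, and put $K_p=\cG(\Z_p)$. Write $\mu_p$ for the Hodge cocharacter and $B=B(G_{\Q_p},\mu_p^{-1})$. To $b\in B$ are attached a dominant Newton cocharacter $\nu_b$, a group $J_b$, and a perfect Igusa variety $\IG_b$ over $\Fpbar$ of dimension $d_b=\langle2\rho,\nu_b\rangle$, on which $G(\A^{\infty,p})\times J_b(\Q_p)$ acts. We order $B$ so that the basic element is smallest. For $b'\le b$ let $\len(b',b)$ be the length of a maximal chain from $b'$ to $b$.

Decompose $G^{\ad}=\prod_aG_a$ into $\Q$-simple factors. As in \cite{KS}, $b$ is \textbf{$\Q$-non-basic} if $\nu_b$ is nontrivial in every $G_a$. In \S\ref{sub:eta} we list a dominant weight $\eta_a$ of $G_a$, obtained by summing a system of strongly orthogonal roots. Put
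\[
r(b):=\min_a\,\langle\eta_a,\nu_b\rangle,\qquad
s(b):=\min_{b'\le b}\big(\lceil r(b')\rceil+\len(b',b)\big).
\]
Then $s(b)\ge1$ exactly when $b$ is $\Q$-non-basic. The formula simplifies under the following condition.
\begin{itemize}
\item[(S)] In each $\Q_p$-simple factor of $G^{\ad}$, the cocharacter $\mu_p$ is nontrivial on at most one $\lqp$-simple factor.
\end{itemize}
This holds at every $p$ if each $G_a(\R)$ has a single noncompact factor. It holds for every datum if $G^{\ad}$ is split at $p$.

Let $\cA_{\mathbf 1}(G)$ be the set of one-dimensional automorphic representations of $G(\A)$ that are trivial on the preimage of $G^{\ad}(\R)^0$. Let $\zeta_b:J_b(\Q_p)\to G(\Q_p)^{\mathrm{ab}}$ be the natural map.

\begin{thmx}\label{thm:A}
Let $b\in B$ be $\Q$-non-basic and $\ell\ne p$. Then $H^i(\IG_b,\lql)=0$ for $0<i<s(b)$. Hence, as $G(\A^{\infty,p})\times J_b(\Q_p)$-modules,
\[
\bigoplus_{i<s(b)}H^i(\IG_b,\lql)\simeq\bigoplus_{\pi\in\cA_{\mathbf 1}(G)}\pi^{\infty,p}\otimes(\pi_p\circ\zeta_b).
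\]
One always has $r(b)/2\le s(b)\le\lceil r(b)\rceil$, and $s(b)=\lceil r(b)\rceil$ if \textup{(S)} holds.
\end{thmx}

The degree $0$ part is \cite[Thm.~A]{KS}, which we use as an input. If $G^{\ad}$ is split at $p$ and $b$ is ordinary, then $s(b)$ is the least real rank of the groups $G_a$.

For Siegel modular varieties we find the exact range.

\begin{thmx}\label{thm:B}
Let $G=\GSp_{2g}$ with $g\ge3$, let $p$ be any prime, and let $b$ be non-supersingular with slopes $\lambda_1,\dots,\lambda_{2g}$. Then
\[
\min\{\,i>0: H^i(\IG_b,\lql)\neq0\,\}=s(b)=\sum_{i=1}^{2g}\Big|\lambda_i-\frac12\Big|.
\]
\end{thmx}

\subsection{Application to central leaves}

Theorem \ref{thm:A} descends to every finite level, and in degrees $1$ and $2$ it has a concrete meaning.

\begin{thmx}\label{thm:C}
Let $C$ be a central leaf of neat level in the Newton stratum of $b$. Then $H^i(C,\lql)=0$ for $0<i<s(b)$. If $s(b)\ge2$, every unit on $C$ is locally constant. If $s(b)\ge3$, the Picard group of $C$ is torsion.
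\end{thmx}

\subsection{Some details on the proof of Theorem \ref{thm:A}}

The automorphic step is a spectral gap. We replace the Howe--Moore estimate used in \cite{KS} by Oh's bound \cite{Oh}, a possibility noted in \cite[Rem.~2.1.4]{KS}, and check that the endoscopic and Levi terms obey the same bound. As a result, no Frobenius weight strictly between $0$ and $r(b)$ survives in the Euler characteristic of $\IG_b$.

Let $i>0$ be minimal with $H^i(\IG_b)\neq0$, and suppose $i<s(b)$. A class of weight $i$ in this group cannot cancel against another degree, so it suffices to produce one. For this we view the tower as a local system on an open part of the \emph{Newton stratum}, and take its intermediate extension, whose low degree cohomology is pure. The obstruction to extending a class comes from the strata $b'<b$. Such a stratum has codimension $\len(b',b)$, so only $H^j(\IG_{b'})$ with $j\le i-\len(b',b)$ matters. These groups are known by induction, which explains the definition of $s(b)$.

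The constant functions on the smaller Igusa varieties remain as a possible obstruction. They give classes pulled back from the stack of local shtukas. We remove them by showing that the cohomology of this stack injects into that of the Shimura variety in low degrees, using a trace map on the Igusa stack of \cite{DHKZ}.

For Theorem \ref{thm:B} we show that the spectral gap is attained by theta lifts from binary quadratic forms.

\subsection{A remark on optimality}

We do not determine the first nonzero degree for every Shimura datum. Besides Theorem \ref{thm:B}, the bound is attained for some unitary groups, and Example \ref{ex:Hilbert} shows that $s(b)$ cannot be replaced by $r(b)$ when (S) fails. We do not expect $s(b)$ to be optimal in all cases of types $B$ and $D$, or at primes of large residue degree.

\subsection{Related work}

The connected components of Igusa varieties were also determined, under an extra hypothesis and by monodromy methods, by van Hoften--Xiao \cite{HX}. Boyer \cite{Boy} computed individual cohomology groups in the Harris--Taylor case from the purity of intermediate extensions. Caraiani--Scholze \cite{CS} prevent cancellation by passing to a minimal Newton stratum. Our induction draws on both ideas. The vanishing theorems of \cite{CS,HL,DHKZ,YZ} concern generic systems of Hecke eigenvalues, whereas we do not localize.

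\subsection{A guide for the reader}

Sections \ref{sec:prelim} and \ref{sec:TF} establish the spectral gap. Section \ref{sec:Sh} is geometric and can be read separately. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:coh}, and Theorem \ref{thm:C} in Section \ref{sec:app}.

\subsection{Notation}

We fix $\lql\simeq\C$ and usually omit the coefficients $\lql$. Cohomology of a tower means the direct limit. We write $\widetilde H^*(\IG_b)$ for the quotient of $H^*(\IG_b)$ by the constant functions. The quasi-split inner form of $G$ is $G^*$, its absolute root system is $\Phi$, and its Weyl group is $W$. The centralizer of $\nu_b$ is $M_b$, and $P_b^{\mathrm{op}}=M_bN$ is the standard parabolic subgroup of $G_{\Q_p}$ with this Levi factor. Finally, $\mu$ is the dominant conjugate of $\mu_p^{-1}$.

\section{Preliminaries on root systems and representation theory}\label{sec:prelim}

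\subsection{Strongly orthogonal roots}\label{sub:eta}

Each $G_a$ is the restriction of scalars of an absolutely simple group over a totally real field $F_a$ unramified at $p$. That group is classical and not of triality type \cite[2.3.8]{Del}. According to its type at a place $v\mid p$, we choose a strongly orthogonal set $\Sigma$ of non-multipliable relative roots, and a Galois-invariant dominant weight $\eta$ whose restriction to the maximal split torus is $\sum_{\alpha\in\Sigma}\alpha$:
\[
\begin{array}{l|l|l}
\text{type}&\Sigma&\eta\\ \hline
A_{n-1}&e_i-e_{n+1-i}\ \ (i\le n/2)&\sum_{i\le n/2}(e_i-e_{n+1-i})\\
{}^2\!A_{n-1}&2e_i\ \ (i\le n/2)&\sum_{i\le n/2}(e_i-e_{n+1-i})\\
C_n\ (n\ge2)&2e_i\ \ (i\le n)&2\sum_{i\le n}e_i\\
B_m,\ {}^2\!D_{m+1}\ (m\ge3)&e_i\pm e_{m+1-i}\ (i\le m/2),\ e_{(m+1)/2}\ (m\text{ odd})&\sum_{i\le\lfloor m/2\rfloor}e_i+\sum_{i\le\lceil m/2\rceil}e_i\\
D_n\ (n\ge4)&e_i\pm e_{n+1-i}\ \ (i\le n/2)&2\sum_{i\le n/2}e_i
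\end{array}
\]
Define $\eta_a$ as the sum of these weights over all $\lqp$-simple factors of $G_a$.

\begin{lemma}\label{lem:roots}
Let $\Psi$ be one of the absolute root systems in the table, and $t$ a nontrivial character of its coroot lattice. For every dominant $\nu$,
\[
\sum_{\alpha\in\Psi^+,\ t(\alpha^\vee)\ne1}\langle\alpha,\nu\rangle\ \ge\ \langle\eta,\nu\rangle .
\]
\end{lemma}

\begin{proof}
Extend $t$ to a character $(t_1,\dots,t_n)$ of $\Z^n$, and call the left side $\gamma$. Both sides are linear in $\nu$, so we may take $\nu$ to be a fundamental coweight when convenient.

In type $A$ the $t_i$ are not all equal. For $\nu=(1^k,0^{n-k})$, the number $\gamma$ counts a set of edges whose removal disconnects the complete bipartite graph $K_{k,n-k}$. Hence $\gamma\ge\min(k,n-k)=\langle\eta,\nu\rangle$.

In type $C$ let $I=\{i:t_i=1\}$. Its complement $J$ is nonempty. The roots $2e_j$ and $e_i\pm e_j$ with $i\in I$, $j\in J$ give
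\begin{equation}\label{eq:typeC}
\gamma\ge2\sum_{j\in J}\nu_j+2\sum_{i\in I,\,j\in J}\max(\nu_i,\nu_j)\ge2\sum_i\nu_i .
\end{equation}

In types $B_n$ and $D_n$, suppose first that there is a nontrivial partition $I\sqcup J$ with $t_i\ne t_j^{\pm1}$ on $I\times J$. Say $n\in J$, and fix $i_0\in I$. Each pair $(i,j)$ contributes $2\max(|\nu_i|,|\nu_j|)$. The pairs $(i,n)$ and $(i_0,j)$ give $\gamma\ge2\sum_{i<n}\nu_i\ge\langle\eta,\nu\rangle$.

Otherwise all $t_i$ lie in $\{z,z^{-1}\}$ with $z^2\neq1$. Then one of $e_i\pm e_j$ is counted for each $i<j$, and in type $B$ so is every $e_i$. In type $B$ the coweight $(1^k,0^{n-k})$ gives $\gamma\ge k+k(n-k)\ge\min(2k,n)$. In type $D$ it gives $\gamma\ge k(n-k)\ge2k$ for $k\le n-2$. Finally $(1^{n-1},\pm1)$ gives $\gamma=u(u-1)+(n-u)(n-u-1)\ge2(n-2)\ge n$ for some integer $u$. Each of these bounds is at least $\langle\eta,\nu\rangle$.
\end{proof}

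Let $H$ be a proper endoscopic group or a proper Levi subgroup of $G^*$ over $\Q$, with roots $\Phi_H\subset\Phi$. By Galois invariance, there is an $a$ such that $\Phi_H$ is proper in every geometric factor of $G_a$. So the lemma yields, for all $\nu'\in W\nu_b$,
\begin{equation}\label{eq:gamma}
\gamma(H,\nu'):=\sum_{\alpha\in\Phi^+\setminus\Phi_H}|\langle\alpha,\nu'\rangle|\ \ge\ r(b).
\end{equation}

\subsection{Chains of Newton points}

The next proposition gives the last sentence of Theorem \ref{thm:A}, by summing along a maximal chain.

\begin{proposition}\label{prop:chains}
If $\len(b',b)=1$ then $r(b)-r(b')\le2$. Under \textup{(S)} one has $r(b)-r(b')\le1$.
\end{proposition}

\begin{proof}
We work in $G^{\ad}_{\Q_p}$, and a bar denotes Galois average. For a Galois orbit $O$ of simple roots, let $\omega_O$ be the sum of the corresponding fundamental weights, and $\bar\alpha_O^\vee$ the average of the coroots. Put
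\[
c_O(b)=\lceil\langle\omega_O,\bar\mu-\nu_b\rangle\rceil,\qquad \xi_b=\bar\mu-\sum_Oc_O(b)\bar\alpha_O^\vee,\qquad \nu_b=\xi_b+\sum_Ot_O(b)\bar\alpha_O^\vee ,
\]
so that $0\le t_O(b)<1$. We use three known facts.
\begin{itemize}
\item $t_O(b)=0$ unless $O$ is orthogonal to $\nu_b$ \cite[\S6]{Cha}.
\item $\len(b',b)=\sum_O(c_O(b')-c_O(b))$; see \cite[Thm.~7.4]{Cha} and \cite[\S3]{Vie}.
\item $\xi_b=\overline{w\mu}$ for some $w\in W$, since $\mu$ is minuscule \cite[Thm.~1.4]{HV}.
\end{itemize}
The first fact shows that $\nu_b$ is the least Galois-invariant dominant element $x\ge\xi_b$. Indeed, $x-\nu_b$ has nonnegative coefficients on the simple coroots outside $M_b$ and is $M_b$-dominant, so all its coefficients are nonnegative. The second fact gives $\xi_b=\xi_{b'}+\bar\alpha_O^\vee$ for one orbit $O$.

Let $\kappa$ be the multiple of the sum of the fundamental coweights of $O$ with $\langle\omega_O,\kappa\rangle=1$. It is dominant and $\kappa\ge\bar\alpha_O^\vee$. With $t=t_O(b')$ we obtain
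\[
\nu_b\le\nu_{b'}+(1-t)\kappa,\qquad\text{hence}\qquad\langle\eta_a,\nu_b-\nu_{b'}\rangle\le(1-t)\langle\eta_a,\kappa\rangle .
\]
The last pairing may be computed in an absolutely simple group. There $\kappa$ is $((\frac1k)^k,(\frac{-1}{n-k})^{n-k})$ or $((\frac1{2k})^k,0,\dots,0,(\frac{-1}{2k})^k)$ in type $A$. In the other types it is $((\frac1k)^k,0,\dots,0)$, or $\frac2n(1,\dots,1,\pm1)$ at a single spin node. So the pairing is at most $2$, and it is at most $1$ if $O$ meets a geometric factor in two roots.

It remains to treat the case where (S) holds and $O$ meets each geometric factor at most once. Put $\beta=\sum_{\alpha\in O}\alpha$. Then $\langle\beta,\xi_b\rangle=\langle\beta,w\mu\rangle\le1$ and $\langle\beta,\bar\alpha_O^\vee\rangle=2$. Therefore
\[
0\le\langle\beta,\nu_{b'}\rangle\le\langle\beta,\xi_{b'}\rangle+2t\le-1+2t ,
\]
and $1-t\le\frac12$.
\end{proof}

\subsection{Estimates for Jacquet modules}\label{sub:Jacquet}

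We recall a standard fact on restriction to the derived group \cite[\S5]{Xu}. The restriction of a discrete automorphic representation has a discrete automorphic constituent. Conversely, every discrete automorphic representation of the derived group arises in this way, with any prescribed automorphic extension of its central character.

\begin{proposition}\label{prop:exponents}
Let $\pi$ be a unitary discrete automorphic representation of $G^*(\A)$ with $\dim\pi>1$. Suppose that $\pi_\infty$ has the infinitesimal character of the trivial representation. If $j>0$ and $j\nu_b$ is integral, every eigenvalue of $(j\nu_b)(p)$ on the unnormalized Jacquet module $(\pi_p)_N$ has absolute value at most $p^{-jr(b)/2}$.
\end{proposition}

\begin{proof}
By a $z$-extension we may assume that the derived group is simply connected. One of its factors $\mathrm{Res}_{F/\Q}H$, corresponding to some $G_a$, acts nontrivially on $\pi$. By strong approximation, $\pi_p$ has no nonzero $H(F_v)$-fixed vector for any $v\mid p$.

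The restriction of $\pi_p$ to the derived group is a finite sum of tensor products of irreducible unitary representations. The center and the other factors contribute absolute value at most $1$ \cite[Prop.~2.1.3]{KS}. So it suffices to prove the following, for each $v\mid p$ and each constituent $\sigma_v$ of $\pi_p|_{H(F_v)}$: a split element $x$ that is central in a standard Levi subgroup and contracts its unipotent radical has eigenvalues of absolute value at most
\begin{equation}\label{eq:Oh}
\prod_{\alpha\in\Sigma}|\alpha(x)|_v^{1/2}
\end{equation}
on the Jacquet module of $\sigma_v$.

Suppose that $H$ has $F_v$-rank at least $2$. By \cite[Thm.~1.1]{Oh}, the smooth matrix coefficients of $\sigma_v$ on the split torus are bounded by a multiple of $\prod_{\alpha\in\Sigma}\Xi_{\mathrm{PGL}_2}(\mathrm{diag}(\alpha(x),1))$, where $\Xi$ is the Harish-Chandra function. At $x^k$ this is the $k$-th power of \eqref{eq:Oh}, up to a polynomial in $k$. Casselman's pairing of Jacquet modules gives the claim.

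In rank one, $H$ is $\SL_2$ or a quasi-split $\mathrm{SU}_3$, and we argue globally. In the first case $\sigma_v$ comes from a cuspidal representation of $\GL_2(\A_F)$ of parallel weight $2$. It is tempered by \cite{Bla}, which gives \eqref{eq:Oh}.

In the second case $\sigma_v$ comes from an infinite-dimensional discrete automorphic representation of $\mathrm U_3$. By Rogawski's classification \cite[Ch.~13]{Rog}, its component at $v$ is tempered, or is a Langlands quotient whose base change to $\GL_3$ has exponents $(u,0,-u)$ with $u\le\frac12$. Here $u=\frac12$ for the packets attached to characters of $\mathrm U_2\times\mathrm U_1$, and otherwise the base change is generic and unitary. For $x=\mathrm{diag}(y,1,y^{-1})$ the eigenvalues are thus bounded by $|y|_v^{2(1-u)}\le|y|_v$, which is \eqref{eq:Oh}.
\end{proof}

\section{Asymptotic analysis of the trace formula}\label{sec:TF}

\subsection{The error terms of Kret--Shin}\label{sub:error}

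Let $b$ be $\Q$-non-basic. As in \cite[\S6.2]{KS}, choose a completely slope divisible representative. Then $\IG_b$ is the perfection of a tower of smooth varieties defined over a finite field. Below, $j$ runs over the multiples of a fixed sufficiently divisible integer.

An \textbf{exponential sum} is a function $j\mapsto\sum c_\alpha\alpha^j$ with finitely many $\alpha\in\C^\times$. If it is $o(R^j)$, then $c_\alpha=0$ whenever $|\alpha|\ge R$. In particular, if it vanishes for large $j$, it vanishes at $j=0$.

Take test functions $\phi^{\infty,p}$ on $G(\A^{\infty,p})$ and $\phi_p$ on $J_b(\Q_p)$, and any transfer $\phi_p^*$ of $\phi_p$ to $M_b(\Q_p)$. In \cite[\S\S7.3--7.4]{KS} one finds functions $f^{(j)}$ on $G^*(\A)$ such that, for large $j$,
\begin{equation}\label{eq:Tdisc}
T^{G^*}_{\disc}(f^{(j)})=\sum_\pi m(\pi)\Tr(f_\infty|\pi_\infty)\Tr(f^{\infty,p}|\pi^{\infty,p})\Tr\big((j\nu_b)(p)\,\phi_p^*\,\big|\,(\pi_p)_N\otimes\delta_{P_b}\big).
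\end{equation}
Here $f_\infty$ is a Lefschetz function for the trivial representation, $f^{\infty,p}$ is a transfer of $\phi^{\infty,p}$, and $\delta_{P_b}((j\nu_b)(p))=p^{jd_b}$. The contributing $\pi$ have bounded level and fixed infinitesimal character, so \eqref{eq:Tdisc} is an exponential sum. One-dimensional $\pi$ give terms with $|\alpha|=p^{d_b}$. By Proposition \ref{prop:exponents}, all others give terms with $|\alpha|\le p^{d_b-r(b)/2}$.

Fix a prime $q\ne p$ at which $G$ is split. We need the $C$-regular functions of \cite[\S3.4]{KS} only through the following consequence of \cite[Lem.~3.1.2, Cor.~3.4.6]{KS}. For each $C$ there are $C$-regular functions $\phi_{q,k}$, for $k\gg0$, and an element $t$ of a split maximal torus $T$, such that for every admissible representation $E$ of $G(\Q_q)$,
\begin{equation}\label{eq:q}
\Tr(\phi_{q,k}|E)=\Tr\big(t^k\,\big|\,J(E)^{T(\Z_q)}\big).
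\end{equation}
Here $J$ is the Jacquet functor of a Borel subgroup. The right side is an exponential sum in $k$. Its value at $k=0$ is $\dim E^{\mathrm{Iw}}$, the dimension of the Iwahori invariants.

The next statement records the exponents that are obtained in the proofs of \cite{KS}.

\begin{proposition}[Kret--Shin]\label{prop:KS}
Fix $\phi^{\infty,p,q}$, $\phi_p$ and $\phi_p^*$. There is a constant $C$ such that, for every $C$-regular $\phi_q$ and all large $j$, the difference
\[
\sum_i(-1)^i\Tr\big(\phi^{\infty,p}\phi_p\,\Fr^j\,\big|\,H^i_c(\IG_b)\big)-T^{G^*}_{\disc}(f^{(j)})
\]
is a finite sum of terms $R(j)=O\big(p^{j(d_b-\gamma(H,\nu')/2)}\big)$ with $\nu'=\omega^{-1}\nu_b\in W\nu_b$. They are of two kinds.
\begin{enumerate}
\item $H$ is a proper elliptic endoscopic group (or a $z$-extension of one). Up to a bounded factor,
\[
R(j)=p^{jd_b/2}\,T^H_{\disc}(h^{(j)})+o\big(p^{j(d_b-\gamma(H,\nu')/2)}\big).
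\]
Here $h_p^{(j)}$ is the $\nu'$-ascent of the $j$-th translate of a fixed function, and $h_\infty$ is a Lefschetz function whose infinitesimal character transfers to that of the trivial representation of $G$.
\item $H=M$ is a proper Levi subgroup. The exponent improves by $|\langle w\rho,\mathrm{pr}_M\nu'\rangle|$ for some $w\in W$, where $\mathrm{pr}_M$ is the projection to the split center. The term vanishes if the constant term of $\phi_p^*$ along $M_b\cap\omega(M)$ has zero orbital integrals.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[(7.2.1), Thm.~7.5.1]{KS}, the alternating trace equals $ST^{G^*}_{\el}(f^{(j)})$ plus endoscopic terms. By \cite[Prop.~2.9.1]{KS}, the difference $ST_{\el}^{G^*}-T_{\el}^{G^*}$ is also a sum of endoscopic terms. The factor $\delta_{P_b}^{1/2}$ in all test functions at $p$ contributes $p^{jd_b/2}$. After it is removed, \cite[Prop.~3.3.2]{KS} splits each endoscopic term into pieces $ST^H_{\el}(h^{(j)})$. Now \cite[Cor.~4.2.3]{KS}, applied to $H$, shows that such a piece is $O(p^{j\langle\rho_H,\nu'\rangle})$ and equals $T^H_{\disc}(h^{(j)})$ up to smaller order. Since $2\langle\rho_H,\nu'\rangle=d_b-\gamma(H,\nu')$, we get (1).

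At the end of \cite[\S4.4]{KS}, the difference $T^{G^*}_{\el}-T^{G^*}_{\disc}$ is written as a finite sum of elliptic terms for proper Levi subgroups $M$, built from the constant terms named in (2). Each is shown to be $O(p^{j(\langle\rho_M,\nu'\rangle+x)})$. For trivial coefficients, the last display there gives $x=\langle w\rho,\mathrm{pr}_M\nu'\rangle\le0$. This is (2).
\end{proof}

By \eqref{eq:gamma}, the difference in the proposition is $O(p^{j(d_b-r(b)/2)})$.

\subsection{Absence of pure classes}

Since the finite-level Igusa varieties are smooth, $H^i(\IG_b)$ has Frobenius weights at least $i$.

\begin{proposition}\label{prop:nopure}
Let $0<i<r(b)$, and suppose that $H^{i'}(\IG_b)=0$ for $0<i'<i$. Then the weight $i$ does not occur in $H^i(\IG_b)$.
\end{proposition}

\begin{proof}
Suppose that it occurs at level $K^p\times K$, with $K\subset J_b(\Q_p)$. Choose a split prime $q$ with $K^p=K^{p,q}K_q$ and $K_q$ hyperspecial. Let $E$ be the weight $2d_b-i$ part of $H_c^{2d_b-i}(\IG_b)^{K^{p,q}\times K}$. By Poincar\'e duality $E^{K_q}\ne0$, and the weight $2d_b-i$ occurs in no other degree.

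Apply Proposition \ref{prop:KS} to the idempotents of $K^{p,q}$ and $K$ and to $\phi_{q,k}$. Compare the terms with $|\alpha|=p^{d_b-i/2}$. There are none in \eqref{eq:Tdisc}, and the error has smaller order. Hence $\Tr(\phi_{q,k}\Fr^j|E)=0$ for all $j$ and all large $k$. Taking $j=0$ and using \eqref{eq:q}, we find $E^{\mathrm{Iw}}=0$, a contradiction.
\end{proof}

\section{Shimura varieties of Hodge type}\label{sec:Sh}

\subsection{Newton strata and the boundary}\label{sub:facts}

Let $S=S_{K^p}$ be the perfection of the geometric special fiber of the canonical integral model, for small $K^p$. Let $\cX$ be the perfect stack of Witt vector $\cG$-shtukas of type $\mu$. There is a Hecke-invariant map $S\to\cX$. Write $N_b\to\cX^b$ for the Newton strata and $X_\mu(b)$ for the affine Deligne--Lusztig variety. We use the following facts.

\begin{itemize}
\item[Fact 1.] $\cX=\varprojlim\cX_n$, where $\cX_n$ is the perfection of the finite type stack of $n$-truncated displays. It is a quotient of $L^n\cG$ by a connected group, and both the space and the group grow by vector groups as $n$ increases \cite{GM}. In particular, pullback along $\cX_{n+1}\to\cX_n$ preserves cohomology. Each $S\to\cX_n$ is the perfection of a smooth surjection (\cite{IKY}, and \cite[Thm.~8.1.10]{MY} for all $p$).
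\item[Fact 2.] Every $\IG_b$ is nonempty, $\cX^b=[X_\mu(b)/J_b(\Q_p)]$, and $N_b=(X_\mu(b)\times\IG_{b,K^p})/J_b(\Q_p)$ compatibly \cite{HK,DHKZ}. The irreducible components of $X_\mu(b)$ are quasi-compact and form a locally finite family \cite[Prop.~2.32]{RZ}.
\item[Fact 3.] $\dim N_b-\dim N_{b'}=\len(b',b)$ for $b'\le b$ \cite{Ham}.
\item[Fact 4.] The closure $Y$ in $S$ of a Newton stratum or of a central leaf is well positioned (\cite[Thm.~F]{MW}, extending work of Lan--Stroh and Mao). Thus let $Z$ be a boundary stratum of the minimal compactification $S^{\min}$, and $\overline Y$ the closure of $Y$ in $S^{\min}$. Before perfection, the punctured toroidal charts along $Z$ are flat over $S$, and jointly faithfully flat over a finite cover of $Z$. The preimages of $Y$ and of $\overline Y\cap Z$ in these charts agree.
\end{itemize}

Let $c$ be the codimension of the boundary of $S^{\min}$, with $c=\infty$ if $S$ is proper.

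\begin{lemma}\label{lem:boundary} The following hold.
\begin{enumerate}
\item $s(b)\le c$ for all $b$.
\item The closure of $N_b$ in $S^{\min}$ meets the boundary in dimension at most $\dim N_b-c$.
\item The union of the $N_b$ with $d_b<c$ is perfectly proper.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A proper rational boundary component is proper in every noncompact real factor of some $G_a$. For $\mathrm U(m,n)$, $\Sp_{2n}$, $\mathrm{SO}(2,n)$ with $n\ge5$, and $\mathrm{SO}^*(2n)$, a proper boundary component has codimension at least $m+n-1$, $n$, $n-1$, and $2n-3$, respectively. The corresponding values of $\langle\eta,\mu\rangle$ are at most $\min(m,n)$, $n$, $2$, and $n/2$. So the codimension is an integer that is at least $\langle\eta_a,\mu\rangle\ge\langle\eta_a,\nu_b\rangle\ge r(b)$.

(2) Flat pullback preserves codimension. Hence $\dim(\overline Y\cap Z)\le\dim Y-c$ for every $Y$ as in Fact 4.

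(3) If $d_b<c$, the same inequality shows that a central leaf in $N_b$ has proper closure in $S$. By Fact 2, a point of $N_b$ over an algebraically closed valued field is isogenous to a point of that leaf. Its abelian variety therefore has good reduction, and the point extends to $S$. The union in question is closed, so it is proper.
\end{proof}

\subsection{Complexes of local origin}\label{sub:local}

The space $|\cX|$ is Noetherian, being the image of $|S|$. So a locally closed substack $\cY\subset\cX$ descends to some $\cY_n\subset\cX_n$, and so does any finite \'etale cover of $\cY$. Put $D(\cY)=\varinjlim_nD^b_c(\cY_n,\lql)$, and let $S_\cY$ be the preimage of $\cY$ in $S$. We use the same letter for a complex and for its pullback to $S_\cY$. By smoothness, this pullback commutes with direct image, exceptional inverse image and intermediate extension along immersions.

For $A\in D(\cY)$ we obtain maps of $G(\A^{\infty,p})$-modules
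\begin{equation}\label{eq:locglob}
H^i(\cY,A)\longrightarrow H^i(S_\cY,A).
\end{equation}
The target is the direct limit over $K^p$, and the action on the source is trivial.

\begin{lemma}\label{lem:charts}
Every nonempty closed substack $\cY\subset\cX^b$ has a nonempty open substack $\cU=[U/K]$, where $U\subset X_\mu(b)$ is locally closed, irreducible and perfectly smooth, and $K\subset J_b(\Q_p)$ is compact open. One may arrange $\dim S_\cU=\dim S_\cY$. Given $n$, every sufficiently small open normal subgroup $K'\subset K$ acts trivially on $U$, and $\cU\to\cX_n$ factors through $[U/(K/K')]$.
\end{lemma}

\begin{proof}
Take an irreducible component of maximal dimension of the preimage of $\cY$ in $X_\mu(b)$. Remove its singular locus and all other components, and call the result $U$. Distinct $J_b(\Q_p)$-translates of $U$ are disjoint. As $U$ is bounded in the affine Grassmannian, its stabilizer $K$ is compact. For the same reason, if $K'$ is small, then $g^{-1}K'g$ lies in a prescribed congruence subgroup of $L^+\cG$ for all $g\in U$.
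\end{proof}

Fix an irreducible admissible representation $\Pi$ of $G(\A^{\infty,p})$. Call a module \textbf{negligible} if $\Pi$ is not a subquotient of it. Call $A\in D(\cY)$ \textbf{$m$-good} if \eqref{eq:locglob} has negligible cokernel for $i<m$ and negligible kernel for $i\le m$. By the five lemma, $m$-good complexes are stable under extensions.

\begin{proposition}\label{prop:good}
Suppose that $\widetilde H^i(\IG_b)$ is negligible for $i<m$. Then every $A\in D(\cX^b)$ concentrated in degrees $\ge e$ is $(m+e)$-good.
\end{proposition}

\begin{proof}
For a closed immersion $\iota$ with open complement $u$, the functors $\iota^!$ and $u^*$ are left exact, and there is a triangle $\iota_*\iota^!A\to A\to Ru_*u^*A$. By Noetherian induction, we may therefore assume that $A\in D(\cU)$ with $\cU$ as in Lemma \ref{lem:charts}.

Choose $K'$ small and pro-$p$. It has no higher cohomology with $\ell$-adic coefficients, so $H^*(\cU,A)=H^*(U,A)^{K/K'}$. By Fact 2 and the K\"unneth formula,
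\[
H^*(S_\cU,A)=\big(H^*(U,A)\otimes H^*(\IG_b)^{K'}\big)^{K/K'} .
\]
Thus \eqref{eq:locglob} is injective, with cokernel $\big(H^*(U,A)\otimes\widetilde H^*(\IG_b)^{K'}\big)^{K/K'}$. This is negligible in degrees below $m+e$.
\end{proof}

\subsection{An injectivity theorem}

In this subsection we fix $K^p$ and use the Igusa stack. Put $\cB=\Bun_{G,\mu_p^{-1}}$, over $\Fpbar$.

\begin{itemize}
\item[Fact 5.] There is a map $\varpi:\Igs\to\cB$ of $\ell$-cohomologically smooth Artin v-stacks of dimension $0$. It is quasi-compact, compactifiable, and representable in spatial diamonds of finite dimension. Its base change to the flag variety is the Hodge--Tate period map $\Sh^\circ_{K^p}\to\Fl$ on the good reduction locus. Its base change to the characteristic $p$ fiber $\Sht$ of the v-stack of $\cG$-shtukas bounded by $\mu_p$ is $S^\diamond\to\Sht$. Over the basic stratum $b_0$ it is $[\IG_{b_0,K^p}/J]\to[*/J]$, with $J=J_{b_0}(\Q_p)$. See \cite[Thms.~I, VII, and \S8]{DHKZ}.
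\item[Fact 6.] The stratum $\cB^b$ is cohomologically smooth of dimension $-d_b$ \cite[Prop.~IV.1.22]{FS}.
\end{itemize}

\begin{theorem}\label{thm:inj}
Let $A\in D(\cX)$ be concentrated in degrees $\ge0$. Then $H^i(\cX,A)\to H^i(S,A)$ is injective for $i\le2c-1$.
\end{theorem}

\begin{proof}
Choose a model $A_0$ of $A$ over the ring of integers $\cO$ of a finite extension of $\Q_\ell$, concentrated in degrees $\ge0$ and with $\mathcal H^0(A_0)$ torsion-free. Put $\Lambda=\cO/\ell^m$ and $A_m=A_0\otimes^L\Lambda$. The stalks of $A_m$ are perfect, of Tor-amplitude in $[0,\infty)$. The cohomology groups of $A_0$ on $\cX$ and on $S$ are finitely generated, and are the inverse limits of those of $A_m$. So it suffices to find an integer $v>0$, independent of $m$, that kills the kernel of $H^i(\cX,A_m)\to H^i(S,A_m)$.

\smallskip
\emph{Step 1: a trace map.} Let $u:\cB'\hookrightarrow\cB$ be the open union of the strata with $d_b<c$. The basic stratum is dense in it, so it is connected. The preimage of $\cB'$ in $\Sh^\circ_{K^p}/K_p$ is the tube of the proper subscheme of Lemma \ref{lem:boundary}(3), and is therefore partially proper. Hence $\varpi$ is proper over $\cB'$.

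The complex $\varpi^!\Lambda$ is invertible. Its pullback to $[\Sh^\circ_{K^p}/G(\Q_p)]$ is trivialized by a Haar measure on $G(\Q_p)$ and the canonical orientations of $\Sh^\circ_{K^p}/K_p$ and $\Fl$, which are smooth rigid spaces of equal dimension. This trivialization descends to $\Igs$; compare \cite[Thm.~8.3.1]{DHKZ}. Indeed, $[\Fl/G(\Q_p)]\to\cB$ is smooth and surjective, and its geometric fibers are $p$-adic period domains, which are connected \cite{GL}. Writing $\cF=R\varpi_*\Lambda$, we obtain maps
\[
\Lambda\to u^*\cF\xrightarrow{\ \mathrm{tr}\ }\Lambda .
\]

The composite is a constant, which we compute on the basic stratum. There $\IG_{b_0,K^p}$ is a profinite set, on which a small open pro-$p$ subgroup $K_0\subset J$ acts freely with a finite number $v>0$ of orbits. The trace is integration against a Haar measure on each $J$-orbit, and these measures give $K_0$ a volume in $\Lambda^\times$. The parts of $\Sh^\circ_{K^p}/K_p$ corresponding to the different $J$-orbits are \'etale quotients of one local Shimura variety, compatibly with orientations. So the Haar measure is the same on all orbits, and the constant is a unit times $v$. Rescale $\mathrm{tr}$ to make it $v$.

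By adjunction we have a map $\cF\to Ru_*\Lambda$ whose composite with $\Lambda\to\cF$ is $v$ times the canonical map. By Fact 6, the exceptional restriction of $\Lambda$ to $\cB^b$ lies in degree $2d_b$. So the cone of $\Lambda\to Ru_*\Lambda$ lies in degrees $\ge2c-1$.

\smallskip
\emph{Step 2: analytification.} A point of $\Sht$ over $\Spa(R,R^+)$ gives a shtuka over $W(R)$, that is, a map $\Spec R\to\cX$. Pulling back along $\Spa(R,R^+)\to\Spec R$ defines a complex $A_m^{\an}$ on $\Sht$. It is constant on each geometric point $\Spa(C,C^+)$.

We claim that $R\Gamma(\cX,A_m)\to R\Gamma(\Sht,A_m^{\an})$ has a retraction. Fix a complete algebraically closed nonarchimedean field $C$ over $\Fpbar$. A perfect affine scheme $T=\Spec R$ over $\cX$ gives functorially a map
\[
T_C:=\Spa(R\,\widehat\otimes\,C,R\,\widehat\otimes\,\cO_C)\to\Sht .
\]
For any bounded constructible complex $A'$ on $T$, the map $R\Gamma(T,A')\to R\Gamma(T_C,A'^{\an})$ is an isomorphism. For constant sheaves this follows from \cite[Thm.~19.5, Prop.~27.2]{Sch}. In general, reduce by a limit argument to $T$ perfectly of finite type. Then resolve by direct images of constant sheaves under finite maps, whose formation commutes with analytification. Taking the limit over all $T\to\cX$ gives the retraction.

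\smallskip
\emph{Step 3: conclusion.} Let $\beta:\Sht\to\cB$ be the natural map. Quasi-compact base change \cite[Prop.~17.6]{Sch} and the projection formula give
\[
R\Gamma(S^\diamond,A_m^{\an})=R\Gamma(\Sht,A_m^{\an}\otimes^L\beta^*\cF).
\]
The projection formula holds because it can be checked on geometric points, where $A_m^{\an}$ is constant and perfect.

Let $x\in H^i(\cX,A_m)$ vanish on $S$. Then $x^{\an}$ vanishes on $S^\diamond$. By Step 1, $vx^{\an}$ maps to zero in $H^i(\Sht,A_m^{\an}\otimes^L\beta^*Ru_*\Lambda)$. The cone of $A_m^{\an}\to A_m^{\an}\otimes^L\beta^*Ru_*\Lambda$ lies in degrees $\ge2c-1$, so $vx^{\an}=0$ when $i\le2c-1$. By Step 2, $vx=0$.
\end{proof}

\section{Cohomology of Igusa varieties}\label{sec:coh}

\subsection{Completion of the proof of Theorem \ref{thm:A}}

By \cite[Thm.~A]{KS} and Proposition \ref{prop:chains}, only the vanishing remains. We argue by induction on $b$. Suppose that $H^i(\IG_b)\ne0$ for some $0<i<s(b)$, and take $i$ minimal. Then $i<r(b)$. We will show that the weight $i$ occurs in $H^i(\IG_b)$, contradicting Proposition \ref{prop:nopure}.

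\smallskip
\emph{Step 1: the choice of $\Pi$.} For $\Q$-non-basic $b'$, the trivial representation of $G(\A^{\infty,p})$ occurs exactly once in $H^0(\IG_{b'})$. This follows from \cite[Thm.~A]{KS} and the density of $G(\Q)$ in $G(\Q_p)\times G(\R)$. Hence the eigenfunction on $\IG_b$ attached to $\pi\in\cA_{\mathbf 1}(G)$ vanishes nowhere, because the characteristic function of its support is invariant. Multiplication by it identifies $H^i(\IG_b)$ with its twist by $\pi^{\infty,p}$.

We can therefore choose an irreducible subquotient $\Pi$ of $H^i(\IG_b)$ that is either trivial or not of the form $\pi^{\infty,p}$ with $\pi\in\cA_{\mathbf 1}(G)$. With this $\Pi$, the module $\widetilde H^0(\IG_{b'})$ is negligible whenever $s(b')\ge1$. By induction and the minimality of $i$,
\begin{equation}\label{eq:ind}
\widetilde H^{i'}(\IG_{b'})\text{ is negligible if }b'<b\text{ and }i'<s(b'),\text{ or if }b'=b\text{ and }i'<i.
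\end{equation}

\smallskip
\emph{Step 2: an intermediate extension.} Apply Lemma \ref{lem:charts} to $\cY=\cX^b$. We get an immersion $u:\cU=[U/K]\to\cX$ such that $S_\cU$ is perfectly smooth of dimension $e=\dim N_b$. Choose $K'$ pro-$p$ as in that lemma, and so small that $H^i(\IG_b)^{K'}$ is not negligible. Let $\cL$ be the direct image of $\lql$ along the finite \'etale cover $[U/K']\to\cU$. Then
\[
H^i(\cU,\cL)=H^i(U),\qquad H^i(S_\cU,\cL)=H^i(U\times\IG_b/K').
\]
Restriction to a closed point of $U$ gives an equivariant surjection
\[
\mathrm{res}:H^i(S_\cU,\cL)\twoheadrightarrow H^i(\IG_b)^{K'} .
\]
It kills the image of $H^i(\cU,\cL)$, since $i>0$.

Normalize the perverse $t$-structure on $\cX$ so that pullback to $S$ is exact. Put $\cP=u_{!*}(\cL[e])[-e]$, and form the triangle
\[
\cP\to Ru_*\cL\to\cQ .
\]
Then $\cQ[e]\in{}^pD^{\ge0}$. On $S$, the complex $\cQ$ is supported on $\overline{S_\cU}\setminus S_\cU$. By Fact 3, this set meets $N_{b'}$ in dimension at most $e-\max(1,\len(b',b))$. Hence the exceptional restriction of $\cQ$ to $\cX^{b'}$ lies in degrees $\ge\max(1,\len(b',b))$.

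For $b'<b$ we have $s(b')+\len(b',b)\ge s(b)\ge i+1$. So Proposition \ref{prop:good} and \eqref{eq:ind} show that all these restrictions, including the one for $b'=b$, are $(i+1)$-good. Therefore $\cQ$ is $(i+1)$-good.

\smallskip
\emph{Step 3: extending a class.} Consider the diagram with exact rows
\[
\begin{array}{ccccccc}
H^i(\cX,\cP)&\to&H^i(\cU,\cL)&\to&H^i(\cX,\cQ)&\to&H^{i+1}(\cX,\cP)\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
H^i(S,\cP)&\to&H^i(S_\cU,\cL)&\to&H^i(S,\cQ)&\to&H^{i+1}(S,\cP).
\end{array}
\]
We have $i+1\le s(b)\le c$ by Lemma \ref{lem:boundary}(1). So the last vertical map is injective, by Theorem \ref{thm:inj}. A diagram chase now embeds the cokernel of
\[
H^i(S,\cP)\oplus H^i(\cU,\cL)\to H^i(S_\cU,\cL)
\]
into the cokernel of the third vertical map, which is negligible. Composing with $\mathrm{res}$, we see that
\begin{equation}\label{eq:final}
H^i(S,\cP)\to H^i(\IG_b)^{K'}
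\end{equation}
has negligible cokernel. Its target is not negligible, so the map is nonzero.

\smallskip
\emph{Step 4: purity.} Fix a level $K^p$ at which \eqref{eq:final} is nonzero. All the objects descend to a finite field, and $\cL$ has weight $0$. Let $\cP^{\min}$ be the intermediate extension of $\cP$ along $w:S\hookrightarrow S^{\min}$, with the same shift. By Lemma \ref{lem:boundary}(2) and the support argument of Step 2, the cone of $\cP^{\min}\to Rw_*\cP$ lies in degrees $\ge c>i$. So $H^i(S,\cP)$ is a quotient of $H^i(S^{\min},\cP^{\min})$, which is pure of weight $i$ by the theorems of Gabber and Deligne \cite[\S5]{BBD}. Thus the weight $i$ occurs in $H^i(\IG_b)$. \qed

\subsection{The Siegel case}\label{sub:Siegel}

We prove Theorem \ref{thm:B}. Let $G=\GSp_{2g}$ with $g\ge3$. Condition (S) holds, and $r:=r(b)=\sum_i|\lambda_i-\frac12|$ is an integer, so $s(b)=r$. We must show that $H^r(\IG_b)\ne0$.

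Let $2h$ be the multiplicity of the slope $\frac12$. Then $M_b=\prod_i\GL_{n_i}\times\GSp_{2h}$. The last factor of $J_b$ is a quaternionic Hermitian similitude group, of Witt index $\lfloor h/2\rfloor$. Call a strongly regular element of $M_b(\Q_p)$ \textbf{relevant} if its stable class comes from $J_b(\Q_p)$. Every function $\phi_p^*$ supported on relevant elements is a transfer of some $\phi_p$, and we use only such functions.

\begin{lemma}\label{lem:small}
The difference in Proposition \ref{prop:KS} is $o(p^{j(d_b-r/2)})$.
\end{lemma}

\begin{proof}
For each $H$ there is a partition $I\sqcup J$ of $\{1,\dots,g\}$, with $J\ne\emptyset$, such that $\Phi_H$ contains $C_I$ and lies in $C_I\times D_J$. In the endoscopic case $\Phi_H=C_I\times D_J$ and $|J|\ge2$ \cite[\S2.1]{Mor}.

If $|J|\ge2$ and $I\ne\emptyset$, the second inequality in \eqref{eq:typeC} is strict, so $\gamma(H,\nu')>r$. If $I=\emptyset$ and $H$ is a Levi subgroup, the roots of $D_g$ outside $\Phi_H$ span, and again $\gamma(H,\nu')>r$. Two cases remain.

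The first is the endoscopic group $H=\mathrm{GSO}_{2g}$. Its adjoint group is simple and $\nu'$ is not central. By \cite[Cor.~2.5.2]{KS}, only one-dimensional representations contribute to the leading term of $T^H_{\disc}(h^{(j)})$. Their infinitesimal character $(g-1,\dots,1,0)$ does not transfer to $(g,\dots,1)$, so $h_\infty$ has trace zero on them.

The second is $M=\GL_1\times\GSp_{2g-2}$. If the $\GL_1$-coordinate of $\nu'$ corresponds to a slope other than $\frac12$, then $\langle w\rho,\mathrm{pr}_M\nu'\rangle\ne0$, because no coordinate of $\rho$ vanishes. If the slope is $\frac12$, then $M_b\cap\omega(M)$ is conjugate to $\prod\GL_{n_i}\times\GL_1\times\GSp_{2h-2}$. This Levi subgroup contains no relevant element, so the term vanishes.
\end{proof}

We next recall the theta correspondence for a binary quadratic space $V$. Write $\theta_V^n(\tau)$ for the local lift to $\Sp_{2n}$ of an irreducible unitary representation $\tau$ of $\mathrm O(V)$.
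\begin{itemize}
\item[(T1)] $\theta^g_V(\tau)$ is irreducible and unitary, has rank two in the sense of Howe, and determines the pair $(V,\tau)$ \cite{Li89}. Its conjugates under $\GSp_{2g}$ are the representations $\theta^g_{xV}(\tau)$, for scalars $x$.
\item[(T2)] If $V$ is anisotropic over $\Q$ and $\tau$ is automorphic, then $\bigotimes_v\theta^g_V(\tau_v)$ lies in the discrete spectrum. Conversely, a discrete automorphic representation of $\Sp_{2g}(\A)$ with one component of rank two equals $\bigotimes_v\theta_{V'}^g(\tau'_v)$, for a binary space $V'$ over $\Q$ and an automorphic $\tau'$ \cite{How,Li97}.
\item[(T3)] Let $V$ be anisotropic over $\Q_p$, with discriminant character $\epsilon$. The unnormalized Jacquet module of $\theta_V^n(\tau)$ for the Levi subgroup $\GL_t\times\Sp_{2n-2t}$ is $(\epsilon|\cdot|\circ\det)\boxtimes\theta_V^{n-t}(\tau)$ \cite{Kud}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:B}]
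Let $V$ be the norm form of an imaginary quadratic field in which $p$ is inert. The compact group $\mathrm{SO}(V)(\R\times\Q_p)$ embeds in $\mathrm{SO}(V)(\Q)\backslash\mathrm{SO}(V)(\A)$. So there is an automorphic character $\chi$ of $\mathrm{SO}(V)$ with $\chi_\infty(z)=z^g$, and with
\[
\chi_p=1\ \text{ if $h$ is even},\qquad \chi_p^2\ne1\ \text{ if $h$ is odd}.
\]
Choose an automorphic representation $\tau$ of $\mathrm O(V)$ containing $\chi$, with $\tau_p$ trivial if $h$ is even. There is no sign obstruction, as $\chi^2\ne1$. By (T2) and \S\ref{sub:Jacquet}, the lift $\bigotimes\theta_V^g(\tau_v)$ occurs in a discrete automorphic representation $\pi$ of $G(\A)$ trivial on $\R_{>0}$.

The component $\theta_V^g(\tau_\infty)$ is the lowest weight module with lowest $K$-type $(g+1,1,\dots,1)$. It is the module $A_{\mathfrak q}$ with Levi subgroup $\mathrm U(1)\times\Sp_{2g-2}(\R)$. Its cohomology is nonzero and lies in degrees congruent to $g$ modulo $2$ \cite{VZ}. Hence $\Tr(f_\infty|\pi_\infty)\ne0$.

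Choose $q\ne p$ with $\pi_q$ unramified. Let $\pi'$ be any representation in \eqref{eq:Tdisc} with $\pi'^{\infty,p,q}\simeq\pi^{\infty,p,q}$. By (T2), its restriction to $\Sp_{2g}(\A)$ contains a theta lift from a pair $(V',\tau')$. By (T1), $V'$ is a multiple of $V$, and $\tau'$ contains an automorphic character $\chi'$ with $\chi'_v=\chi_v^{\pm1}$ for almost all $v$. Automorphic induction to $\GL_2$ and strong multiplicity one give $\chi'=\chi^{\pm1}$. It follows that $\pi'_\infty\simeq\pi_\infty$, and that $\pi'_p|_{\Sp_{2g}}$ is a sum of representations $\theta^g_{xV}(\tau'_p)$ with $\tau'_p\supset\chi_p$. By (T3), every eigenvalue of $(j\nu_b)(p)$ on $(\pi'_p)_N$ has absolute value exactly $p^{-jr/2}$.

Now suppose that $H^r(\IG_b)=0$. By Theorem \ref{thm:A}, the weight $2d_b-r$ does not occur in $H^*_c(\IG_b)$. By Lemma \ref{lem:small}, the terms of \eqref{eq:Tdisc} with $|\alpha|=p^{d_b-r/2}$ then sum to zero, for $\phi_q=\phi_{q,k}$ with $k$ large. Given $\phi_p^*$ and a level away from $p$ and $q$, only finitely many representations contribute, independently of $k$. So we can choose $\phi^{\infty,p,q}$ to isolate $\pi^{\infty,p,q}$ among them. Setting $j=0$ and using \eqref{eq:q}, we get $\Tr(\phi_p^*|E\otimes\delta_{P_b})=0$ for the finite length representation
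\[
E=\bigoplus_{\pi'}\big((\pi'_p)_N\big)^{\oplus\, m(\pi')\dim(\pi_q')^{\mathrm{Iw}}} .
\]
Thus the character of $E$ vanishes at every relevant element.

Let $h_0\in\{0,1\}$ be the parity of $h$, and put
\[
L=\prod_i\GL_{n_i}\times\GL_2^{\lfloor h/2\rfloor}\times\GSp_{2h_0}\subset M_b .
\]
This Levi subgroup transfers to $J_b$, so all its elliptic maximal tori do too. Let $y\in L(\Q_p)$ be elliptic and strongly regular, and let $z$ be a central element of $L(\Q_p)$ that contracts the standard unipotent radical in $M_b$. Then $yz^n$ is relevant for large $n$. By Casselman's theorem \cite{Cas}, the character of the Jacquet module $E_L$ vanishes at $yz^n$ for large $n$. It is an exponential sum in $n$, so it vanishes at $y$.

Finally restrict $E_L$ to $L\cap\Sp_{2g}$ and apply (T3). If $h$ is even, we obtain a multiple of a single character. If $h$ is odd, we obtain a fixed character of the linear factors, tensored with a sum of supercuspidal representations $\theta^1_{xV}(\tau'_p)$ of $\SL_2(\Q_p)$. In both cases the summand $\pi'=\pi$ is nonzero. By the orthogonality relations, the character of such a representation does not vanish identically on the elliptic set. This contradiction proves the theorem.
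\end{proof}

\section{Applications to geometry}\label{sec:app}

\subsection{Central leaves}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The perfection of $C$ is the quotient of $\IG_b$ by a compact open subgroup of $G(\A^{\infty,p})\times J_b(\Q_p)$. Taking invariants in Theorem \ref{thm:A} gives the vanishing.

The units of the smooth variety $C$, modulo locally constant ones, form a free abelian group of finite rank. It embeds in $H^1(C,\Z_\ell(1))$ by Kummer theory, so it is trivial if $s(b)\ge2$. Since the ground field is $\Fpbar$, the group $\mathrm{Pic}(C)$ is an extension of a finitely generated group by a divisible torsion group. The Kummer sequence bounds its rank by $\dim H^2(C,\lql)$, which is zero if $s(b)\ge3$.
\end{proof}

\subsection{The $\mu$-ordinary locus}

In the $\mu$-ordinary case, classes in the critical degree can be taken from the Shimura variety itself.

\begin{proposition}\label{prop:ord}
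Let $b$ be $\mu$-ordinary and $i\le s(b)$. Every infinite-dimensional irreducible $G(\A^{\infty,p})$-subquotient $\Pi$ of $H^i(\Sh_{K_p,\overline\Q})$ occurs in $H^i(\IG_b)$.
\end{proposition}

\begin{proof}
Smooth toroidal compactifications identify $H^i(\Sh_{K_p,\overline\Q})$ with $H^i(S)$. As $S$ is perfectly smooth, the exceptional restriction of $\lql$ to $N_{b'}$ lies in degrees $\ge2\len(b',b)$. For $b'<b$ we have $s(b')+2\len(b',b)>s(b)$. By Theorem \ref{thm:A} and Proposition \ref{prop:good}, the kernel of $H^i(S)\to H^i(N_b)$ is negligible. Finally $N_b$ is a central leaf \cite[Lem.~8.1.3]{KS}, so $H^i(N_b)\subset H^i(\IG_b)$.
\end{proof}

For instance, take the unitary similitude group of an anisotropic Hermitian form with signature $(m,n)$ at one real place and definite at the others. Theta series give nonzero holomorphic forms of degree $\min(m,n)$ at some level \cite[Ch.~VIII]{BW}. For almost all $p$ at which the group splits, the ordinary Igusa variety therefore has nonzero cohomology in degree $s(b)=\min(m,n)$.

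\begin{example}\label{ex:Hilbert}
Consider a Hilbert modular surface at an inert prime $p$, and let $b$ be ordinary. Then $r(b)=2$ and $s(b)=1$. Tian and Xiao \cite{TX} observed that the intersection matrix of the supersingular curves degenerates on the part of an eigenform with equal Satake parameters at $p$. The base change of an elliptic curve over $\Q$ with $a_p=0$ is such a form.

So at a suitable level there is a nonzero combination $D$ of supersingular curves that is orthogonal to all of them. On a toroidal compactification, $D^2=0$ and $D$ is orthogonal to the divisor of the Hasse invariant, which has positive square. By the Hodge index theorem, the class of $D$ vanishes. The Gysin sequence then gives $H^1(N_b)\neq0$. Thus $H^1(\IG_b)\ne0$, and the lower bound $r(b)/2$ in Theorem \ref{thm:A} is attained.
\end{example}

\end{document}
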